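\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amssymb,enumerate,geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}\newcommand{\I}{\mathcal I}\newcommand{\J}{\mathcal J}
\newcommand{\D}{\mathcal D}\newcommand{\Reg}{\mathcal R}\newcommand{\V}{\mathcal V}
\newcommand{\e}{\varepsilon}\newcommand{\al}{\alpha}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\sA}{\mathsf A}\newcommand{\sB}{\mathsf B}\newcommand{\sL}{\mathsf L}
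\newcommand{\sg}{\mathsf g}

\begin{document}
\title{Level Spacings of Random Hecke Operators on $SU(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g_1,\dots,g_k$ be a fixed number $k\ge2$ of independent Haar elements of $SU(n)$, and let $\pi$ be a non-trivial irreducible representation given by a fixed pair of Young diagrams. We prove that, as $n\to\infty$, the empirical distribution of the unfolded spacings of $\sum_a(\pi(g_a)+\pi(g_a)^{-1})$ converges to the GOE law if $\pi$ is self-dual and to the GUE law otherwise. This is the large rank form of a prediction of Gamburd, Jakobson and Sarnak. It includes Hastings' random quantum expanders of fixed degree. If the diagrams have $\ell$ boxes, the matrix has size $N\asymp n^\ell$ but depends on only $O(N^{2/\ell})$ random parameters. The main step shows that the covariance of the matrix under Brownian motion on the group, compressed to a spectral window, is close to that of a Gaussian ensemble on all small scales down to the level spacing.
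\end{abstract}
\maketitle

\section{Introduction}

Wigner proposed random matrices as a model for nuclear energy levels, and Bohigas, Giannoni and Schmit \cite{BGS} conjectured that the same laws govern quantum systems with chaotic classical motion. The evidence for such statements is usually a histogram. One takes a single spectrum $x_1\le\dots\le x_N$, unfolds it to $\tilde x_j:=NF(x_j)$ with the limiting distribution function $F$, and records for an interval $I_N\subset[0,N]$
\[
\widehat{\mathcal G}(I_N,s):=\frac{\#\{j:\tilde x_j,\tilde x_{j+1}\in I_N,\ \tilde x_{j+1}-\tilde x_j\le s\}}{\#\{j:\tilde x_j,\tilde x_{j+1}\in I_N\}},
\]
with $0/0:=0$. This is compared with the Gaudin--Mehta distribution function $\mathcal G_\beta$, the law of a typical gap in the $\mathrm{Sine}_\beta$ process of intensity one. The cases $\beta=1$ and $\beta=2$ are the bulk limits of the GOE and the GUE \cite{Mehta}.

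Convergence of $\widehat{\mathcal G}$ was proved for the classical compact groups by Katz and Sarnak \cite{KS} and by Soshnikov \cite{So}. Schubert and Venker \cite{SV}, whose work is our starting point, proved it for the whole unfolded spectrum of unitary invariant ensembles and repulsive particle systems. In these models level repulsion is written into the joint density. Bulk universality is also known for many models without such a formula, among them Wigner matrices \cite{EY}, sums $A+UBU^*$ \cite{CL} and, very recently, regular graphs of fixed degree \cite{HHW,OAI} and polynomials in Wigner matrices \cite{Poly}. In each of them the number of random variables is at least of the order of the number of levels. The systems which motivated the theory have few parameters and a huge number of levels. For such systems there are results on coarser quantities, such as the local law of Benigni and Cipolloni \cite{BeC} for the SYK model and the spectral ramp of Ippoliti \cite{Ip}.

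Gamburd, Jakobson and Sarnak \cite{GJS} proposed a clean test case. For elements $g_1,\dots,g_k$ of a compact group and an irreducible unitary representation $\pi$ of large dimension, consider the Hecke operator
\begin{equation}\label{H}
H:=\sum_{a=1}^k\big(\pi(g_a)+\pi(g_a)^{-1}\big).
\end{equation}
For generic elements of $SU(2)$ they predicted, on the basis of numerical experiments, that the unfolded spacings follow the GOE law if $\pi$ is real and the GSE law if $\pi$ is quaternionic.

The dimension of $\pi$ becomes large if either the highest weight or the rank of the group grows. We study the second limit, in which much is known about the extreme eigenvalues. For the adjoint representation, $H/2k$ is the random quantum expander of Hastings \cite{Ha}, who determined its spectral gap. Tensor powers were treated by Hastings and Harrow \cite{HH}. Bordenave and Collins \cite{BC} proved strong asymptotic freeness for every fixed pair of Young diagrams, and this was extended to much larger representations in \cite{MS,CGV}. These results give the limiting density and the absence of outliers. They do not resolve individual levels in the bulk.

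We prove the predicted spacing law in this limit, for every $k\ge2$ and every fixed non-trivial pair of diagrams. To our knowledge it is the first proof of Wigner--Dyson statistics for a natural ensemble whose number of random parameters is an arbitrarily small power of its dimension.

\section{Statement of Results}

Fix $k\ge2$ and partitions $\lambda,\mu$ with $\ell:=|\lambda|+|\mu|\ge1$. Let $\pi$ be the irreducible representation of $U(n)$ with highest weight $(\lambda_1,\lambda_2,\dots,0,\dots,-\mu_2,-\mu_1)$. Its dimension $N$ is of order $n^\ell$. Put $\beta=1$ if $\lambda=\mu$ and $\beta=2$ otherwise. If $\beta=1$, then $\pi$ is real, and we use a basis in which its matrices are real.

Let $g=(g_1,\dots,g_k)$ be Haar distributed on $SU(n)^k$ or on $U(n)^k$, and let $x_1\le\dots\le x_N$ be the eigenvalues of \eqref{H}. We unfold with the distribution function $F$ of the Kesten--McKay density
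\[
\rho(E)=\frac{k\sqrt{4q-E^2}}{\pi(4k^2-E^2)},\qquad |E|<2\sqrt q,\quad q:=2k-1 .
\]
The interval $(-2\sqrt q,2\sqrt q)$ is called the bulk.

\begin{theorem}\label{main}
Let $I_N\subset[0,N]$ be intervals with $\liminf|I_N|/N>0$. Then
\[
\lim_{n\to\infty}\E\sup_{s\ge0}\big|\widehat{\mathcal G}(I_N,s)-\mathcal G_\beta(s)\big|=0 .
\]
\end{theorem}

The choice $I_N=[0,N]$ is allowed. The case $\lambda=\mu=(1)$ reads as follows.

\begin{corollary}
For every fixed $k\ge2$, the empirical distribution of the unfolded spacings of the quantum channel $B\mapsto\frac1{2k}\sum_a(g_aBg_a^*+g_a^*Bg_a)$ on $M_n(\C)$ converges in probability to the GOE law.
\end{corollary}

\begin{remark}
The original prediction of \cite{GJS}, in which the group is fixed, is not proved here. The diagrams $\lambda,\mu$ stay fixed throughout, and we obtain no rate in Theorem \ref{main}.
\end{remark}

Theorem \ref{main} will be deduced from a local law and a universality result. Let $m_\rho(z):=\int\rho(x)(x-z)^{-1}dx$, and let $\tr$ denote the normalized trace. An event holds with high probability (w.h.p.) if its complement has probability $O(N^{-p})$ for every $p$.

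\begin{theorem}\label{univ}
Let $J$ be a compact interval of positive length in the bulk.
\begin{enumerate}
\item For every $\delta>0$ there is $\gamma>0$ such that w.h.p.\ $|\tr(H-z)^{-1}-m_\rho(z)|\le N^{-\gamma}$ for all $z$ with $\Re z\in J$ and $N^{-1+\delta}\le\Im z\le1$.
\item If $E$ is uniform on $J$ and independent of $g$, then $\sum_j\delta_{N\rho(E)(x_j-E)}$ converges in law to the $\mathrm{Sine}_\beta$ process of intensity one.
\end{enumerate}
\end{theorem}

Let us outline the proof. Under Brownian motion on the group, $H$ receives a noise that spans only $O(n^2)$ directions. We show that in a narrow spectral window this noise has nearly the covariance of a GOE or GUE matrix. Integration by parts then gives the microscopic loop equations, which characterize $\mathrm{Sine}_\beta$ by a theorem of Bourgade and Huang \cite{BH}. The comparison of covariances is proved by induction on the width of the window. One argument narrows the window by a small power of $N$ and loses most of the precision. A second argument restores the precision. It uses a triangular system of equations for tensor networks, which can be truncated because every large network is small.

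Several ingredients come from earlier work. The induction starts from \cite{BC} and the polynomial method of \cite{CGTV,CGV,MS}. Moving spectral parameters along characteristics is a standard device, see \cite{HL,SW}, and the gain from centering observables between resolvents is known from \cite{CES}. Bounding a pairing by a product of row and column operators is familiar from noncommutative Khintchine inequalities \cite{HP,Bu}. Smallness of crossings as a source of freeness is the theme of \cite{BBV}.

Section \ref{sec_reg} sets up the induction and reduces Theorem \ref{univ} (1) to three propositions. These are proved in Sections \ref{sec_init}, \ref{sec_step} and \ref{sec_diag}. Section \ref{sec_rest} contains the proofs of Theorem \ref{univ} (2) and Theorem \ref{main}.

\section{Comparison of Covariances -- Proof of Theorem \ref{univ} (1)}\label{sec_reg}

We write $X\prec Y$ if $|X|\le N^cY$ w.h.p.\ for every $c>0$. The unnormalized trace and Hilbert--Schmidt norm are $\Tr$ and $\|\cdot\|_2$. Energies $E$ range over a compact subset of the bulk, on which multiplicative constants may depend. Put
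\[
\omega(z):=2k-\frac{z^2}{2k},\quad P(z,m):=\omega(z)m^2+\Big(1-\frac1k\Big)zm+1-\frac1{2k},\quad\kappa(E):=\frac12\sqrt{4q-E^2}.
\]
Then
\begin{equation}\label{KM}
P(z,m_\rho(z))=0,\qquad \omega(E)m_\rho(E\pm i0)+\tfrac12(1-\tfrac1k)E=\pm i\kappa(E).
\end{equation}

\subsection{The two covariances}
Let $(\xi_\nu)$ be a basis of the Hermitian $n\times n$ matrices, traceless in the case of $SU(n)$, with $\Tr\xi_\nu\xi_{\nu'}=\delta_{\nu\nu'}/n$. Write $\pi(e^{it\xi_\nu})=e^{itX_\nu}$. The Casimir operator $c_\pi:=\sum X_\nu^2$ is a scalar, equal to $\ell+O(1/n)$. Let $\I$ be the set of pairs $\al=(a,\nu)$, and let $\partial_\al$ be $c_\pi^{-1/2}$ times the derivative along $g_a\mapsto e^{it\xi_\nu}g_a$. These derivatives are antisymmetric for the Haar measure and commute with $\Delta:=\sum\partial_\al^2$. With $u_a:=\pi(g_a)$,
\[
V_\al:=\partial_\al H=ic_\pi^{-1/2}(X_\nu u_a-u_a^*X_\nu),\qquad \Delta H=-H .
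\]
We will compare the covariance $\Phi(B):=\sum_\al V_\al BV_\al$ with
\begin{equation}\label{Phi0}
\Phi_0(B):=2k\tr B-\frac1{2k}\tr(HB)H+\frac{2-\beta}N\Big(2kB^T-\frac1{2k}HB^TH\Big).
\end{equation}
Take orthogonal bases $(W_\nu)$ of the Hermitian and $(W'_\nu)$ of the anti-Hermitian $N\times N$ matrices, with real entries if $\beta=1$. Normalize them by $\sum W_\nu BW_\nu=\tr B+(2-\beta)B^T/N$ and $\sum W'_\nu BW'_\nu=-\tr B+(2-\beta)B^T/N$. Let $(A_j)_{j\in\J}$ consist of the Hermitian matrices
\[
\sqrt{2k}\,W_\nu,\qquad (8k)^{-1/2}(HW_\nu+W_\nu H),\qquad(8k)^{-1/2}(HW'_\nu-W'_\nu H),
\]
with signs $\sigma_j=-1,+1,-1$ respectively. For $\al\in\I$ put $A_\al:=V_\al$ and $\sigma_\al:=1$. Sums without a stated range run over $\I\cup\J$ for Latin indices and over $\I$ for $\al$. We set $\partial_j:=0$ for $j\in\J$. Expanding the products gives
\begin{align}
\sum_i\sigma_iA_iBA_i&=\Phi(B)-\Phi_0(B),\label{split}\\
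-\sum_{j\in\J}\sigma_j\Tr(A_jB)\Tr(A_jB')&=\frac1N\Tr\Big[\Big(2kB-\frac{HBH}{2k}\Big)\big(B'+(2-\beta)B'^T\big)\Big].\label{merge}
\end{align}
Each $\Delta A_i$ equals $-A_i$ or $0$.

An \emph{array} $Y$ is a family of matrices with finitely many indices. If each index is declared to be \emph{opened} or \emph{closed}, then $Y$ becomes a block matrix from $\C^N\otimes\ell^2(\text{closed indices})$ to $\C^N\otimes\ell^2(\text{opened indices})$, called a \emph{flattening}. Let $\|Y\|_\flat$ be the largest norm of a flattening, and let $\|Y\|_2$ be their common Hilbert--Schmidt norm. For Hermitian matrices with one index, $\|Y\|_\flat^2=\|\sum Y_i^2\|$. The norm $\|\cdot\|_\flat$ is submultiplicative for arrays with different indices. Hence it is bounded for $A=(A_i)$ and for its derivatives of any fixed order, such as $\partial A=(\partial_jA_i)$.

In terms of the matrix units $e_{uv}$ we have
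\begin{equation}\label{units}
A_j=N^{-1/2}\sum_{u,v}T_{j,uv}e_{uv}\quad(j\in\J),\qquad\|T\|\le C .
\end{equation}
In particular $\sum_\J A_jBA_j\le C\tr B$ for $B\ge0$. Moreover
\begin{equation}\label{bessel}
\sum_{j\in\J}|\tr A_jB|^2\le CN^{-2}\tr|B|^2,\qquad\sum_\al|\tr V_\al B|^2\le Cn^{-2}\tr|B|^2 .
\end{equation}
The second bound is Bessel's inequality for the $\xi_\nu$, acting on one factor of the tensor space $(\C^n)^{\otimes\ell}$ that contains $\pi$.

\subsection{The induction}
Fix a center $E$ and a scale $\eta\le1/2$. Define
\begin{gather*}
G(y):=(H-E-iy)^{-1},\qquad\varrho:=\tr\Im G(\eta),\qquad\av B:=\varrho^{-1}\tr\big(B\Im G(\eta)\big),\qquad\hat B:=B-\av B,\\
D:=\Big(\eta\int_\eta^1\Im G(y)\frac{dy}y\Big)^{1/2},\qquad a_i:=\eta^{-1/2}D\hat A_iD,\qquad U(y):=\eta D^{-2}G(y).
\end{gather*}
As functions of $H$ we have $D^2\asymp\eta|G(\eta)|$. Thus $D$ is a soft projection onto the window of width $\eta$ around $E$, and $\|U(y)\|\le C$ for $|y|\ge\eta$. Note that
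\begin{equation}\label{one}
\int_\eta^1\Im U(y)\,\frac{dy}y=1 .
\end{equation}
Put $\Sigma(B):=\sum_i\sigma_ia_iBa_i$ and $R(B):=\sum_{i,j}a_iBa_j\otimes|j\rangle\langle i|$. The operator $R(B)$ first opens one index and then closes another. We monitor the following quantities.
\begin{enumerate}[\quad(R1)]
\item $|\tr G(y)-m_\rho(E+iy)|$.
\item $(N\eta)^{-1}|\Tr\Sigma(U(y))U(y')|$.
\item $\|\Sigma(U(y))\|$.
\item $\|R(U(y))\|$.
\item $\|\sum\sigma_ia_i\otimes a_i\|$, \ $\|\sum\sigma_ia_i\otimes\bar a_i\|$ \ and \ $(N\eta)^{-1}\|\sum\sigma_i|a_i\rangle\langle a_i|\,\|$.
\end{enumerate}
The last operator acts on the Hilbert--Schmidt space. The second norm in (R5) is the norm of $\Sigma$ on that space.

We say that $\Reg(\eta,\gamma)$ holds if $\sqrt\eta+(N\eta)^{-1}\le N^{-\gamma}$ and all these quantities are $\prec N^{-\gamma}$, uniformly for $E$ in any compact subset of the bulk and $\eta\le|y|,|y'|\le C_0$, for any fixed $C_0$. All quantities are Lipschitz in $(E,\eta,y,y')$ with constant $N^C$. So the bounds hold simultaneously in the parameters and may be used at a random center.

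\begin{proposition}\label{init}
There are $c_0,\gamma_0>0$ such that $\Reg(\eta_0,\gamma_0)$ holds for $\eta_0:=N^{-c_0}$. On this scale $\|D\,\partial A\,D\|_\flat\prec N^{-3\gamma_0}$. Furthermore
\begin{equation}\label{kolm}
\sup_x\big|N^{-1}\#\{j:x_j\le x\}-F(x)\big|\prec N^{-\gamma_0}.
\end{equation}
\end{proposition}

\begin{proposition}\label{step}
For $0<\gamma\le\gamma_0$ there is $\theta>0$ such that $\Reg(\eta,\gamma)$ with $\eta\le\eta_0$ implies $\Reg(\eta',\gamma/20)$, uniformly for $N^{-\theta}\eta\le\eta'\le\eta$.
\end{proposition}

\begin{proposition}\label{restore}
There is $\gamma_1>0$, and for every small $\delta>0$ there is $\gamma(\delta)\in(0,\gamma_0]$, with the following property. Let $N^{-1+\delta}\le\eta_*\le\eta_0$, and suppose that $\Reg(\eta,\gamma')$ holds uniformly on $[\eta_*,\eta_0]$ for some $\gamma'>0$. Then $\Reg(\eta,\gamma(\delta))$ holds uniformly on $[\eta_*,\eta_0]$, and the quantities \textup{(R2), (R3), (R5)} are $\prec N^{-\gamma_1}$ there.
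\end{proposition}

\begin{proof}[Proof of Theorem \ref{univ} (1)]
Start from Proposition \ref{init} and apply Propositions \ref{step} and \ref{restore} alternately, with $\gamma=\gamma(\delta)$. After at most $1+1/\theta$ rounds we reach the scale $N^{-1+\delta}$. The theorem is the bound on (R1).
\end{proof}

It will matter in Section \ref{sec_rest} that $\gamma_1$ does not depend on $\delta$. We collect some consequences of $\Reg(\eta,\gamma)$. Let $\|Y\|_\eta:=\|Y\|_\flat+(N\eta)^{-1/2}\|Y\|_2$, and let $\Gamma$ be the Gram matrix $\Gamma_{ij}:=(N\eta)^{-1}\Tr a_ia_j$.

\begin{lemma}\label{basic}
Assume $\Reg(\eta,\gamma)$ with $\eta\le\eta_0$ and $\gamma\le\gamma_0$. Then the following hold w.h.p.
\begin{enumerate}
\item $\varrho\asymp1$, \ $\|D\|\asymp1$, \ $\|D\|_2^2\prec N\eta$, \ and $\sum_\J|\av{A_j}|^2\le C/(N^2\eta)$.
\item $\sum_\al a_\al U(y)a_\al=\varsigma(y)D^2+O_\prec(N^{-\gamma})$ for $y\ge\eta$, where the scalar $\varsigma(y)$ equals $\varsigma_0+O(y)$ with $\varsigma_0:=i\kappa(E)-E/2$.
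\item $\sum_\al a_\al^2\le C(\log N)D^2+O_\prec(N^{-\gamma})$ \ and \ $\|a\|_\eta\prec1$.
\item $\|\Gamma\|$ exceeds the third quantity in \textup{(R5)} by at most $C(N\eta)^{-2}$. The part of $R(U(y))$ outside the $\I\times\I$ block has norm $\prec\|\Gamma\|^{1/2}+(N\eta)^{-1}$.
\item $\|\Sigma(B)\|_2^2\prec N\eta\,\|\Sigma(B)\|\,\|B\|$ for all $B$.
\item $\|D\,\partial A\,D\|_\eta\prec N^{-\gamma_0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from (R1) and \eqref{bessel}. For $\|D\|\ge c$, note that if no eigenvalue lies within $L\eta$ of $E$, then $\varrho\le2L^{-1}\tr\Im G(L\eta)$. By (1) and \eqref{units}, the array $(a_j)_{j\in\J}$ has norm $\|\cdot\|_\eta\prec1$, its Gram matrix has norm $O((N\eta)^{-2})$, and omitting the hats changes it by $O_\prec(1/N\eta)$ in $\|\cdot\|_\eta$. So (R3) and \eqref{split} give $\sum a_\al U(y)a_\al=D\Phi_0(G(y))D+O_\prec(N^{-\gamma})$. Since $\|D(H-E)D\|\le C\eta$, this is (2) with $\varsigma(y)=2km_\rho(z)-(1+zm_\rho(z))E/2k$ and $z=E+iy$, see \eqref{KM}. Part (3) follows from (2), (R2) and \eqref{one}.

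The first claim of (4) follows from the bound on the Gram matrix of $(a_j)_{j\in\J}$. For the second, consider the block in which the opened index $j$ lies in $\J$, and omit the hat on $A_j$. By \eqref{units}, it maps $(\phi_i)$ to a vector of squared norm at most
\[
\frac C{N\eta}\sum_v\Big\|\sum_i(D\phi_i)_v\,a_iU(y)D\Big\|_2^2\le C\|\Gamma\|\sum_i\|\phi_i\|^2 .
\]
The remaining block is treated by taking adjoints. Part (5) holds because the trace norm of $\Sigma(B)$ is at most $\|B\|\|a\|_2^2$.

For (6), let $D_0$ be the matrix $D$ on scale $\eta_0$, so that $D\le CD_0$. Let $Q$ be the spectral projection on $\{D_0\ge N^{-\gamma_0}\}$. Then $\|D(1-Q)\|\le CN^{-\gamma_0}$, and $\|Q\,\partial A\,Q\|_\flat\prec N^{-\gamma_0}$ by Proposition \ref{init}. Insert $Q+(1-Q)$ on both sides of $\partial A$ and use (1).
\end{proof}

\section{The Initial Scale -- Proof of Proposition \ref{init}}\label{sec_init}

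We will choose $\eta$ to be a small power of $1/n$, so errors of size $\eta^{-C}/n$ are negligible. This allows several reductions. A Haar element of $U(n)$ can be realized as $e^{i\phi}$ times a Haar element of $SU(n)$ with $|\phi|\le\pi/n$, and the additional direction $\xi_\nu=1/n$ has norm $1/n$. So it suffices to treat $U(n)$. By \eqref{bessel} and $\varrho\ge c\eta$, we may omit the hats, and $\|\Gamma\|^{1/2}$ is negligible. This disposes of the third quantity in (R5) and, by the computation for Lemma \ref{basic} (4), of the blocks of (R4) outside $\I\times\I$. The term with $B^T$ in \eqref{Phi0} is negligible in (R2), (R3) and the second norm of (R5). If $\beta=1$, the first two norms in (R5) coincide. If $\beta=2$, then $\|\sum_\J\sigma_jA_j\otimes A_j\|\le C/N$.

By Jackson's theorem we may replace $D$ and $G(y)$ by polynomials in $H$ of degree $\eta^{-C}$, with error $\eta^{10}$ on $[-2k,2k]$. We keep the same letters for them.

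\subsection{Fixed scales}
In this subsection $\eta$ and the polynomials are fixed and $n\to\infty$. We write $Y\approx Y'$ if $\|Y-Y'\|\le\e$ w.h.p.\ for each fixed $\e>0$. We write $\lesssim$ for inequalities that hold w.h.p.\ up to a factor $C\log^C(1/\eta)$.

We view $g$ as a representation of the free group $\F$ on $k$ generators. By asymptotic freeness \cite{Vo} and concentration on $U(n)^k$ \cite{Me},
\begin{equation}\label{words}
\tr w(g)\approx0\qquad\text{for }w\ne e .
\end{equation}
Let $\tau$ be a tensor product of copies of the defining representation and its conjugate, and let $P_0$ be the projection on its invariant vectors. The theorem of Bordenave and Collins \cite{BC} and concentration give, for $f\in\C[\F]$ and w.h.p.,
\begin{equation}\label{BC}
\|\tau(f)(1-P_0)\|\le\|f\|_{C^*_r(\F)}+o(1),\qquad \|f\|_{C^*_r(\F)}\le\sum_j(1+j)\Big(\sum_{|w|=j}|f(w)|^2\Big)^{1/2}.
\end{equation}
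The second bound is Haagerup's inequality \cite{Haa}. Put $\|f\|_*:=\sup_wq^{|w|/2}|f(w)|/(1+|w|)$. Let $h\in\C[\F]$ be the sum of the generators and their inverses. For a polynomial $\phi$, the element $\phi(h)$ is radial. Pairing it with the indicator of a sphere and using Haagerup's inequality gives $\|\phi(h)\|_*\le\int|\phi|\rho$. Hence the elements $f_D,f_G$ that represent $D^2$ and $G(y)$ satisfy
\begin{equation}\label{star}
\|f_D\|_*\lesssim\eta,\qquad\|f_G\|_*\lesssim1 .
\end{equation}
Multiplication by a generator changes $\|\cdot\|_*$ by a bounded factor. Let $\Psi(B):=c_\pi^{-1}\sum X_\nu BX_\nu$.

\begin{lemma}\label{fixed}
Let $f\in\C[\F]$, and let each of $D_1,\dots,D_4$ be of the form $D$, $Du_a^{\pm1}$ or $u_a^{\pm1}D$.
\begin{enumerate}
\item $\tr\pi(f)\approx f(e)$, \ $\tr|\Psi(\pi(f))-f(e)|^2\approx0$, \ and $\|\Psi(\pi(f))\|\lesssim\|f\|_*$.
\item The operators $D_1(\Psi(\pi(f))-f(e))D_2$ and $\sum D_1X_\nu\pi(f)X_{\nu'}D_2\otimes|\nu'\rangle\langle\nu|$ have norm $\lesssim\sqrt\eta\,\|f\|_*$.
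\item The map $B\mapsto D_1(\Psi-\tr)(D_3BD_4)D_2$ has norm $\lesssim\eta^2$ on the Hilbert--Schmidt space. If $\beta=2$, then also $\|\sum D_1X_\nu D_3\otimes D_2X_\nu D_4\|\lesssim\eta^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Realize $\pi$ on traceless tensors in $\V=(\C^n)^{\otimes\ell}$, with $\tau(g)=g^{\otimes|\lambda|}\otimes\bar g^{\otimes|\mu|}$, see \cite{Ko}. Then $X_\nu=\sum_j\xi_\nu^{(j)}$, where $\xi^{(j)}$ acts on the $j$-th factor as $\xi$ or $-\bar\xi$ according to its type. For $j\ne l$, the operator $\sum_\nu\xi_\nu^{(j)}\xi_\nu^{(l)}$ is a transposition divided by $n$ if the types agree. Otherwise it is $-P_{jl}=-\iota\iota^*$, where the isometry $\iota$ inserts the invariant unit vector in the factors $j,l$. Traceless tensors are those annihilated by all $P_{jl}$.

Consider $\sum_\nu\xi_\nu^{(j)}\tau(w)\xi_\nu^{(l)}$. For $j=l$ it is $\approx1_{w=e}$, by \eqref{words}. For distinct factors of equal type it is $O(1/n)$. For opposite types it is $-\iota_{w^{-1}}(\text{unitary})\iota_{w^{-1}}^*$, where $\iota_w:=w^{(j)}\iota$. The last operator has rank $n^{\ell-2}$, and it vanishes on traceless tensors if $w=e$. By \eqref{words}, the isometries $\iota_w$ have asymptotically orthogonal ranges. As $\Psi$ preserves the trace, this proves (1).

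Next consider $\sum\xi_\nu^{(j)}\tau(w)\xi_{\nu'}^{(l)}\otimes|\nu'\rangle\langle\nu|$. For $j=l$ its norm is $1/n$. For $j\ne l$ it equals $\iota^l_w\tau(w)(\iota^j_{w^{-1}})^*$, where $\iota_w^l\phi:=(\tau(w)\xi_\nu^{(l)}\tau(w)^{-1}\phi)_\nu$. For fixed $l$, these are again isometries with asymptotically orthogonal ranges.

In both situations $\tau(v)\iota_w$ is $\iota_{v\cdot w}$ times a unitary. Here $\F$ acts by conjugation on $\F\setminus\{e\}$ in the first situation, and by left multiplication on $\F$ in the second. The set $\{v:v\cdot w=w'\}$ lies in a coset of an infinite cyclic group, so it has at most $2r+1$ elements of length at most $r$. Hence $\|\iota_{w'}^*\tau(f')\iota_w\|\lesssim\|f'\|_*$ for every $f'$. Let $\mathbf I_r$ be the row operator $(\iota_w)_{|w|=r}$, and extend the $D_i$ to $\V$ by replacing $\pi$ with $\tau$. By \eqref{star}, both $\|D_1\mathbf I_r\|^2$ and $\|\mathbf I_r^*D_2\|^2$ are $\lesssim\min(1,q^r\eta)$. The norms in (2) are therefore
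\[
\lesssim\|f\|_*\sum_r(1+r)q^{-r/2}\min(1,q^r\eta)\lesssim\sqrt\eta\,\|f\|_* .
\]

For (3), let $(\V',\tau')$ be $(\bar\V,\bar\tau)$ or $(\V,\tau)$, and let $P_0$ project on the invariant vectors of $\V\otimes\V'$. By Schur's lemma, $P_0$ restricts to $B\mapsto\tr B$ on $\pi\otimes\bar\pi$, and to zero on $\pi\otimes\pi$ if $\beta=2$. So up to $O(1/n)$, both $\Psi-\tr$ and $\sum X_\nu\otimes X_\nu$ are compressions of bounded multiples of a sum of projections $P_{jl}(1-P_0)$, with $j$ a factor of $\V$ and $l$ a factor of $\V'$. By \eqref{words},
\[
\iota^*\big(\tau(f_1)\otimes\tau'(f_2)\big)\iota\approx\sum_wf_1(w)f_2(w)\tau''(w),
\]
where $\tau''$ acts on the remaining factors. By \eqref{BC}, this has norm $\lesssim\|f_1\|_*\|f_2\|_*$ off the invariant vectors. In view of \eqref{star}, the two weights on either side of $P_{jl}(1-P_0)$ thus contribute a factor $\lesssim\eta$.
\end{proof}

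Now observe that
\[
\Phi(B)=\sum_a\big[\Psi(u_aBu_a^*)+u_a^*\Psi(B)u_a-\Psi(u_aB)u_a-u_a^*\Psi(Bu_a^*)\big].
\]
By Lemma \ref{fixed}, replacing $\Psi$ by $\tr$ changes (R2), (R3) and the second norm in (R5) by $\lesssim\sqrt\eta$. The result of this replacement is
\[
2k\tr B-\frac1{2k}\tr(HB)H-\sum_{u}\tr(u^\circ B)u^\circ,\qquad u^\circ:=u-H/2k,
\]
where $u$ runs over the $u_a^{\pm1}$. The last sum is $\approx0$ for $B=G(y)$, since $f_G$ is radial. Its contribution to (R5) is at most $\eta^{-1}\sum_u\tr|Du^\circ D|^2$. If $u^\circ=\pi(s^\circ)$, then
\[
\tr|Du^\circ D|^2\approx\sum_w(f_Ds^\circ)(w)\,(s^\circ f_D)(w).
\]
On the sphere $|w|=r$, the first factor depends only on the last letter of $w$, and the second only on the first letter. Both have mean zero and are $\lesssim(1+r)q^{-r/2}\eta$. The number of words with prescribed first and last letters is independent of these letters up to $O(1)$, because the non-backtracking matrix on the letters has eigenvalues $q$ and $\pm1$. So the sum is $\lesssim\eta^2$.

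Lemma \ref{fixed} also bounds (R1), (R4) and, for $\beta=2$, the first norm in (R5). Thus all quantities are $\lesssim\sqrt\eta$.

Finally, the array $D\,\partial V D$ is built from $DX_\nu X_{\nu'}u_aD$ and its adjoint. A flattening that opens $\nu$ or closes $\nu'$ has squared norm at most $C\|\Psi(D^2)\|$ or $C\|\Psi(u_aD^2u_a^*)\|$, which is $\lesssim\eta$. The remaining flattening is covered by Lemma \ref{fixed} (2) with $f=\delta_e$. For $j\in\J$, expansion of $W_\nu$ and $W'_\nu$ in matrix units shows that every flattening of $D\,\partial A_jD$ has squared norm at most $C\tr D^2\lesssim\eta$.

\subsection{Polynomially small scales}
The orthogonal projection from $\V$ onto $\pi$ is the product of a Young projection and the projection on traceless tensors. The latter is an interpolation polynomial in $n\sum P_{jl}$, whose eigenvalues lie in a fixed finite set of affine functions of $n$. So both projections are combinations of Kronecker delta tensors with coefficients rational in $n$.

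Call $Y_n$ an \emph{expression of degree $Q$} if it is a linear combination, with coefficients independent of $n$, of contractions of at most $Q$ factors. The allowed factors are $g_a$, $\bar g_a$, Kronecker deltas and members of a fixed finite set of rational functions of $n$. The number of free indices is bounded by a fixed constant. The next lemma is an instance of the polynomial method, in the form of \cite[Section 1.2]{CGV}.

\begin{lemma}\label{poly}
Let $Y_n$ be an expression of degree $Q$ with $\|Y_n\|\le1$ for all $g$ and all $n\ge n_0$. Suppose that $\|Y_n\|\le b$ w.h.p.\ as $n\to\infty$. Then, for all $n\ge n_0$, $j\ge1$ and $0<\e<1$,
\[
\mathbb P(\|Y_n\|\ge b+\e)\le C_jn^{C}(Q/\e)^{Cj}n^{-j},
\]
where $C$ does not depend on $j$, and neither constant depends on the expression.
\end{lemma}

\begin{proof}
Let $\phi$ be a polynomial of degree $s\ge1$, let $\|\phi\|$ be its maximum modulus on $[0,1]$, and put $L:=CsQ$. By the Weingarten formula, $\E\tr\phi(Y_n^*Y_n)$ is a rational function of $x=1/n$ for $n\ge L$. Its denominator can be taken to be $p(x)^L\prod_{r\le L}(1-r^2x^2)^{kL}$, for a fixed polynomial $p$ with $p(0)=1$, and its numerator has degree at most $CL^2$. On $[0,L^{-5}]$ the denominator is close to one, and the function is bounded by $\|\phi\|$ at the points $1/n$, which are $L^{-10}$-dense. Markov's inequality for polynomials bounds its $j$-th derivative on this interval by $C_jL^{Cj}\|\phi\|$. Taylor's formula gives linear functionals $\nu_i$ with $|\nu_i(\phi)|\le C_iL^{Ci}\|\phi\|$ and
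\[
\Big|\E\tr\phi(Y_n^*Y_n)-\sum_{i<j}\nu_i(\phi)n^{-i}\Big|\le C_jL^{Cj}n^{-j}\|\phi\| .
\]
For $n\le L^5$ this bound is trivial. Expansion in Chebyshev polynomials extends it to smooth $\phi$, with $Q^{Cj}\|\phi\|_{C^{Cj+2}}$ in place of $L^{Cj}\|\phi\|$. Take $\phi\ge0$ equal to $0$ below $b^2$ and to $1$ above $(b+\e)^2$. The expectation then decays faster than any power of $n$, so all $\nu_i(\phi)$ vanish. The claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{init}]
The operators bounded in the previous subsection are expressions of degree $\eta^{-C}$, with norm at most $\eta^{-C}$ for all $g$. Here we treat each pair of generator labels separately and identify the index space of $\nu$ with $\C^n\otimes\C^n$. Apply Lemma \ref{poly} after normalizing, with $\e=\eta^C$. Its bound is uniform in the expression, so we may now put $\eta=N^{-c_0}$. For small $c_0$, all the required quantities are at most $\eta^{1/3}$ w.h.p. The same argument applies to $\tr\phi(H)-\int\phi\rho$, where $\phi$ approximates a step function smoothed on scale $\eta$. This gives \eqref{kolm}.
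\end{proof}

\section{Narrowing the Window -- Proof of Proposition \ref{step}}\label{sec_step}

Put $K:=N^\theta$ and $\e:=N^{-\gamma/2}$. The exponents in powers $K^C$ below are absolute, and we take $\theta$ so small that $K^C\e^{1/8}\le N^{-\gamma/20}$ for each of them. We use the noncommutative Khintchine inequality in the following form \cite{HP}: a homogeneous Gaussian chaos of order one or two, with coefficient array $Y$ of polynomial size, has norm $\prec\|Y\|_\flat$.

Choose a constant $c_1$ with $c_1\kappa(E)\ge1$ on the given compact set, and let $t:=c_1\eta$. Let $(\sg_\al)$ be standard Gaussians independent of $g$, and put
\[
g_a':=\exp\Big(i\sqrt{t/c_\pi}\sum_\nu\sg_{a\nu}\xi_\nu\Big)g_a .
\]
Then $g'$ is Haar distributed, so it suffices to prove the claim for $g'$. We condition on a value of $g$ for which the bounds $\prec N^{-\gamma}$ in $\Reg(\eta,\gamma)$ and Lemma \ref{basic} hold with $\e$, and the bounds $\prec1$ hold with $K^{1/10}$.

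\subsection{The linearized perturbation}
Let $\eta/K\le y\le C_0$. Negative $y$ are handled by taking adjoints. Put $\tilde y:=y+\kappa(E)t\ge\eta$, $U:=U(\tilde y)$, $Z:=\sqrt{c_1}\sum\sg_\al a_\al$ and
\[
\sA:=\eta^{-1}D\Big(H-E-iy-\frac{tE}2+\sqrt t\sum_\al\sg_\al\hat V_\al\Big)D=U^{-1}+Z+c_1\varsigma_0D^2 .
\]

\begin{lemma}\label{fock}
We have $\|\sA^{-1}\|\prec K^C$. If $Y=R(\sA^{-1}-U)$, or $Y=\sum_id_ia_i(\sA^{-1}-U)a_i$ with deterministic $|d_i|\le1$, then $\|Y\|\prec K^C\e^{1/8}$.
\end{lemma}

\begin{proof}
\emph{Invertibility.} Let $Q$ project on $\{|H-E|\ge K\eta\}$. Lemma \ref{basic} (3) and the Khintchine inequality give $\|Z\|\prec1$ and $\|QZQ\|\prec K^{-1/2}$. Let $\chi:=\chi_0(K^{1/4}\|QZQ\|+K^{-1}\|Z\|)$, where $\chi_0$ is Lipschitz, equal to $1$ on $[0,1]$ and to $0$ beyond $2$. Then $\chi=1$ w.h.p. On the support of $\chi$, the block $Q\sA Q$ is a small perturbation of a function of $H$ of modulus at least $c$. Therefore $\|Q\phi\|\le C\|\sA\phi\|+CK\|(1-Q)\phi\|$. Since $\Im\sA=-(y/\eta)D^2$, we also have $\|(1-Q)\phi\|^2\le CK^2\|\phi\|\|\sA\phi\|$. Hence $\|\sA^{-1}\|\le CK^4$ on the support of $\chi$.

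\emph{Action on polynomials.} We let all matrices act on vector-valued functions of $\sg$, with the $L^2$ norm. Write $\sg_\al=b_\al+b_\al^*$ with $b_\al=\partial/\partial\sg_\al$. Then $Z=\sL+\sL^*$ with $\sL:=\sqrt{c_1}\sum b_\al^*a_\al$. For a constant matrix $B$,
\[
c_1^{-1}\sL^*B\sL=\sum_\al a_\al Ba_\al+\nabla^*R(B)\nabla .
\]
Let $d:=\lceil\e^{-1/2}\rceil$. On polynomials of degree at most $2d$ we have $\|\nabla\|^2\le2d$. We use (R4), Lemma \ref{basic} (2) and \eqref{one}, together with $\|\tilde yD^2U\|\le\eta$ and $U^*D^2U=(\eta/\tilde y)\Im U$. On such polynomials this gives
\begin{gather}
(\sL^*U\sL-c_1\varsigma_0D^2)U=O(d\e),\label{f1}\\
\sL^*U^*D^2U\sL=\frac{\kappa t}{\tilde y}D^2+O(d\e),\qquad\sL^*\sL\le C(\log N)(D^2+d\e).\label{f2}
\end{gather}
In both cases of the lemma, $Y=\mathsf f(\sA^{-1}-U)\mathsf e$. Here $\mathsf e\phi:=(a_j\phi)_j$ opens an index, and $\mathsf f$ closes an index with $a_i$ or $d_ia_i$. By (R4), the operators $\sL^*U\mathsf e$ and $\mathsf fU\sL$ are $O(\sqrt d\,\e)$ on these polynomials.

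Let $\phi$ have degree at most $d$ and norm one. Define $\phi_0:=\mathsf e\phi$ and $\phi_{j+1}:=-\sL U\phi_j$ for $j<M:=\lceil K^2\rceil\le d$. Since $\kappa t/\tilde y\le1-c/K$, \eqref{f2} shows that $\|DU\phi_j\|^2+K^{-2}\|\phi_j\|^2$ decreases by a factor $1-c/2K$ at each step. Hence $\|\phi_j\|\le K^Ce^{-cj/4K}$. Now
\[
\sA\sum_{j<M}U\phi_j=\phi_0-\phi_M+\sL^*U\phi_0+\sum_{j\le M-2}(c_1\varsigma_0D^2-\sL^*U\sL)U\phi_j+c_1\varsigma_0D^2U\phi_{M-1},
\]
and by \eqref{f1} this equals $\phi_0+O(K^Cd\e)$. Apply $\chi\mathsf f\sA^{-1}$. The terms $\mathsf fU\phi_j$ with $j\ge1$ contain the factor $\mathsf fU\sL$. So $T:=\chi Y$ satisfies $\|T\phi\|\le K^Cd\e$.

\emph{Moments.} For any $\phi$, the part of degree greater than $d$ has norm at most $d^{-1/2}\|\nabla\phi\|$. As $\|T\|\le K^C$ pointwise,
\[
\|T\phi\|^2\le K^C\big(\e\|\phi\|^2+\e^{1/2}\|\nabla\phi\|^2\big).
\]
Apply this to the columns of $(T^*T)^p$, and put $\mu_j:=\E\Tr|T|^j$. Pointwise we have $\|\nabla T\|_\flat\le K^C$. Using singular value decompositions and $x^jy^{r-j}\le x^r+y^r$, we get $\E\|\nabla(T^*T)^p\|_2^2\le C_pK^C\mu_{4p-2}$. Therefore
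\[
\mu_{4p+2}\le C_pK^C(\e\mu_{4p}+\e^{1/2}\mu_{4p-2}).
\]
H\"older's inequality gives $\mu_{4p+2}\le C_pN^C(K^C\e^{1/8})^{4p+2}$ for every $p$, which proves the lemma.
\end{proof}

\subsection{Completing the proof of Proposition \ref{step}}
Put $E':=E+\sqrt t\sum\sg_\al\av{V_\al}$. Primes will denote objects at the point $g'$, with center $E'$ and scale $\eta'\in[\eta/K,\eta]$. Call a quantity \emph{small} if it is $\prec K^C\e^{1/8}$.

The GUE matrices $\sum_\nu\sg_{a\nu}\xi_\nu$ are bounded w.h.p. By Taylor's formula and $\Delta H=-H$,
\[
H'=H+\sqrt t\sum\sg_\al V_\al-\frac t2H+\frac t2\sum(\sg_\al\sg_{\al'}-\delta_{\al\al'})\partial_\al V_{\al'}+O(t^{3/2}).
\]
Lemma \ref{basic} (6) and the Khintchine inequality give $\eta^{-1}D(H'-E'-iy)D=\sA+O_\prec(\e)$. So $\sB(y):=\eta D^{-1}G'(y)D^{-1}$ differs from $\sA^{-1}$ by a small amount. In particular $D'^2\le K^CD^2$, that is, $T:=D'D^{-1}$ has norm at most $K^C$.

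Apply Lemma \ref{fock} with $d_i$ the indicator of the family $\sqrt{2k}W_\nu$. Up to small errors, $Y$ is then $2kD^2(\tr G'(y)-\tr G(\tilde y))$. Since $\|D\|\asymp1$ and $|E'-E|\le C\sqrt\eta$, the new quantity (R1) is small. In particular $\varrho'\asymp1$.

Let $\check a_i:=\eta^{-1/2}D(A_i'-\av{A_i})D$. By Taylor's formula and Lemma \ref{basic} (6), $\|\check a-a\|_\eta$ is small. The change of centering is
\[
\eta^{-1/2}\big(\av{A_i'}'-\av{A_i}\big)=\frac{\Tr\check a_i\Im\sB(\eta')}{\varrho'N\eta},\qquad\Im\sB(\eta')=\frac{\eta'}\eta\sB(\eta')^*D^2\sB(\eta') .
\]
It is small in $\ell^2$, because $\|\Gamma\|\le C\e$ and $\|\Im\sB(\eta')\|_2\le K^C\sqrt{N\eta}$. So $\tilde a_i:=\eta^{-1/2}D(A'_i-\av{A_i'}')D$ also has $\|\tilde a-a\|_\eta$ small. Now
\[
a_i'=\sqrt{\eta/\eta'}\;T\tilde a_iT^*,\qquad a_i'U'(y)a_j'=T\tilde a_i\sB(y)\tilde a_jT^* .
\]
The first identity shows that the new quantities (R5) are small. The second, with Lemma \ref{fock}, shows the same for (R3) and (R4).

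The new quantity (R2) is $(N\eta)^{-1}|\sum\sigma_i\Tr\tilde a_i\sB(y_1)\tilde a_i\sB(y_2)|$. At a small cost we replace $\tilde a$ by $a$ and $\sB(y_j)$ by the corresponding $\sA_j^{-1}$. The trace becomes
\[
\Tr\Sigma(U_1)U_2+\Tr\Sigma(\sA_1^{-1})(\sA_2^{-1}-U_2)+\Tr\Sigma(U_2)(\sA_1^{-1}-U_1).
\]
The matrix $\sA^{-1}-U=-\sA^{-1}(Z+c_1\varsigma_0D^2)U$ has Hilbert--Schmidt norm $\prec K^C\sqrt{N\eta}$. By (R2) and Lemma \ref{basic} (5), each of the three terms is $N\eta$ times a small quantity.

These bounds hold simultaneously for $E$ in a polynomially fine grid. The point $g'$ does not depend on $E$, and $E\mapsto E'$ is $N^C$-Lipschitz with $E'-E=o(1)$. So the bounds hold for all centers in a slightly smaller compact interval. \qed

\section{Diagrams -- Proof of Proposition \ref{restore}}\label{sec_diag}

The spectrum may move as a whole by much more than $\eta$, so we let the center move with it. Fix $E_0$ in the bulk, put $\kappa:=\kappa(E_0)$, and define $E_\eta=E_\eta(g)$ by
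\begin{equation}\label{center}
\tr\arctan\frac{H-E_\eta}\eta=\int\arctan\frac{x-E_0}\eta\,\rho(x)\,dx .
\end{equation}
This is a smoothed quantile of the spectrum. It is bounded and smooth in $(g,\eta)$, and $E_\eta-E_0\prec N^{-\gamma_0}$ by \eqref{kolm}. From now on all objects have center $E_\eta$. Differentiating \eqref{center} gives
\begin{equation}\label{dG}
\partial_\al E_\eta=\av{V_\al},\qquad\partial_\al G(y)=-G(y)\hat V_\al G(y).
\end{equation}

\subsection{Definition of the diagrams}
All parameters $y$ satisfy $\eta\le|y|\le C$. A \emph{combination} is a finite sum of integrals over such parameters against deterministic complex measures of bounded total variation.

A \emph{segment} is a matrix $S_r(y):=\eta|y|^{r-1}G(y)^r$ with $r\ge1$, or one of the \emph{short segments}
\[
\sqrt\eta\,S_r(y)\ \ (r\ge1),\qquad\frac\eta{|y|}S_r(y)\ \ (r\ge2),\qquad\eta\Im G(\eta)=S_1(\eta)S_1(-\eta).
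\]
Short segments are combinations of the $S_r(y)$.

\begin{lemma}\label{prod}
If $S,S'$ are segments, then $SS'$ and $S(H-E_\eta)S'$ are combinations of short segments.
\end{lemma}

\begin{proof}
Let $y,y'>0$ and $y_t:=ty+(1-t)y'$. Then $S_r(y)S_{r'}(y')$ is a constant times
\[
\int_0^1(ty)^{r-1}((1-t)y')^{r'-1}\eta^2G(y_t)^{r+r'}dt,
\]
and the scalar weight is at most $y_t^{r+r'-2}$. For $S_r(y)S_{r'}(-y')$ use partial fractions. The powers $j\ge2$ are bounded multiples of $\eta^2y^{j-2}G(y)^j$ or $\eta^2y'^{j-2}G(-y')^j$. The first powers combine to $O(\eta^2/(y+y'))$ times
\[
G(y)-G(-y')=2i\Im G(\eta)+i\int_{[-y',-\eta]\cup[\eta,y]}G(v)^2dv .
\]
So $SS'$ is a combination of short segments of the last two kinds. Multiplying these by $H-E_\eta$ gives $\eta(S_{r-1}\pm iS_r)$ and $\eta\Re S_1(\eta)$.
\end{proof}

A \emph{simple vertex} is the array $\eta^{-1/2}\hat A_i$. A \emph{small vertex} is one of the arrays
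\[
\eta^{1/4}A_i,\qquad\eta^{(j-1)/2}\partial_{i_1}\cdots\partial_{i_j}A_i\quad(j\ge1),
\]
possibly multiplied by the indicator of a deterministic set of indices $i$. A \emph{loop} is $(N\eta)^{-1}$ times the trace of an alternating product of $v\ge1$ vertices and $v$ segments. \emph{If $v=1$, the segment must be short.} A loop made of one simple vertex and $\eta\Im G(\eta)$ vanishes, and we discard it. The \emph{scalar factors} are $E_\eta-E_0$ and
\[
\psi_r(y):=|y|^{r-1}\Big(\tr G(y)^r-\int\frac{\rho(x)\,dx}{(x-E_0-iy)^r}\Big).
\]
A \emph{diagram} $X$ is a product of loops, scalar factors and a power of $\varrho^{-1}$, in which the indices are paired by \emph{wires}. A wire joins two different vertices and stands for the sum $\sum_i\sigma_i$. A wire between two simple vertices is a \emph{chord}. Let $c(X)$ be the number of wires and $e(X)$ the number of scalar factors. Constants may now depend on the shape of the diagram. Every diagram is deterministically bounded by a power of $N$, so bounds with $\prec$ pass to expectations.

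\subsection{Large diagrams are small}

\begin{lemma}\label{network}
For every $0<\gamma\le\gamma_0$ there is $\gamma^*>0$ such that $\Reg(\eta,\gamma)$ with $\eta\le\eta_0$ implies $X\prec N^{-\gamma^*(c(X)+e(X))}$ for every diagram $X$.
\end{lemma}

\begin{proof}
Write each segment as $DUD$ and absorb the factors $D$ into the vertices. Simple vertices become $a_i$. We have $\|U\|\le C$, and $\|U\|_2\prec\sqrt{N\eta}$ for short segments.

The expressions in (R1)--(R4) have derivatives with $y^j\partial_y^j(\cdot)\prec1$ for all $j$. Landau--Kolmogorov interpolation on $[y,2y]$ therefore extends the bounds (R1)--(R4) to all segments, with exponent $\gamma/4$. By Lemma \ref{basic}, there is a negative power $\e$ of $N$, depending only on $\gamma$, with the following properties. The scalar factors, the extended quantities (R2)--(R5) and $\|\Gamma\|^{1/2}$ are $\prec\e$. A small vertex with $j$ indices has norm $\|\cdot\|_\eta\prec\e^j$. We may thus ignore the scalar factors.

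Let $X$ have $c$ wires, $r$ loops and $h$ wire ends at small vertices. We will read the vertices in some order. Each wire is opened at the end read first and closed at the other end. This writes $X$ as a product of flattenings, tensored with identities, each of norm $\prec1$. A \emph{peak} is a pair of neighbouring simple vertices, read consecutively, of which the first opens a wire and the second closes one. A peak acts as $R(U)$ or $\Sigma(U)$, so it gains a factor $\e$. Distinct peaks are disjoint.

\emph{Step 1: $X\prec\e^{\max(r,h)}$.} Read the loops one after another, each as a product of maps on the Hilbert--Schmidt space. The first and last vertices of a loop are bounded by their Hilbert--Schmidt norms, which cancels the factor $(N\eta)^{-1}$. In a loop with one vertex, the short segment takes the place of one of the two. This gives $X\prec\e^h$.

Each loop without small vertices also gains $\e$. If it has a wire to an earlier loop, we start at that vertex. If it has a wire to a later loop, we end at that vertex. In either case $\|a\|_2$ is replaced by $(N\eta\|\Gamma\|)^{1/2}$. If all its wires are internal and it has two vertices, we use (R2). If it has more, we cut it between two neighbours joined by a chord, or anywhere if there are none. The second vertex then opens a wire and the last but one closes a wire, so there is a peak among the interior vertices.

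\emph{Step 2: few loops.} Choose $M$ with $\e^M\le N^{-7}$, and then integers $L_1,L_2,L$, each large in terms of the previous ones. By Step 1 we may assume $r+h<t/10$, where $t:=c/L$. Cut each loop into arcs of $L$ vertices and at most one shorter arc. There are at most $3t$ arcs. At least $t$ of them are \emph{clean}, meaning that they have $L$ vertices, all of which are ends of chords.

Insert a sum over basis vectors at each cut, at the cost of a factor $N$ per cut. Each arc now acts on its own copy of $\C^N$. It can be read in either direction, by transposition, and different arcs can be interleaved at will. If the two ends of a chord lie on different arcs and are read consecutively, we gain $\e$ by (R5). So if two arcs are joined by chords whose ends occur in the same order on both, or in opposite orders, then reading the two arcs together gains $\e$ from each of these chords. We call such a family a \emph{ladder}.

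At least $t/3$ clean arcs belong to one of the following three types. In each case we find $Mt$ gains.

(a) \emph{The arc contains both ends of at least $L_1$ chords.} By Ramsey's theorem, $3M$ of them span intervals that are pairwise disjoint, pairwise nested or pairwise crossing. In the first case each interval contains a peak. In the other two cases one more cut turns them into a ladder.

(b) \emph{The arc is joined to some other arc by at least $L/L_2$ chords.} The graph of such pairs of arcs has degree at most $L_2$, so it has a matching of size at least $t/(12L_2)$. By the Erd\H os--Szekeres theorem, each matched pair carries a ladder of at least $\sqrt{L/L_2}$ chords. This suffices for large $L$.

(c) \emph{Neither holds.} The chords leaving the arc then reach at least $L_2/2$ different arcs. Hence the arc has at least $L_2/2-1-2L_1\ge L_2/3$ pairs of neighbours whose chords lead to two different other arcs. Read the arcs one after another in a uniformly random order. Each such pair is a peak with probability $1/6$. So some order has at least $tL_2/54\ge Mt$ peaks.

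We have made at most $6t$ cuts. Thus $X\prec N^{6t}\e^{Mt}\le N^{-c/L}$.
\end{proof}

We define $\gamma_1$ as the exponent $\gamma^*$ that belongs to $\gamma=\gamma_0$.

\subsection{Change of scale}
Let all parameters move with the scale as $y=\pm(\eta+s)$ with $s\ge0$ fixed, and put
\[
\D:=\tfrac12\Delta-\kappa\,\partial_\eta .
\]
Write $X=\varpi X^0$, where $\varpi$ collects the explicit powers of $\eta$ and $|y|$ in the definitions. Set $\D'X:=\eta\varpi\,\D X^0$.

The function $\varpi$ is nondecreasing in $\eta$. Indeed, the powers of $|y|$ are nonnegative, and a loop with $v\ge2$ vertices contains $\eta$ with exponent at least $v-v/2-1\ge0$. For $v=1$, the exponent is nonnegative because the segment is short and the one exception has been discarded. Since $\E\Delta X^0=0$, it follows that
\begin{equation}\label{flow}
|\E X(\eta)|\le|\E X(\eta_0)|+\frac1\kappa\int_\eta^{\eta_0}|\E\,\D'X(\eta')|\,\frac{d\eta'}{\eta'} .
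\end{equation}
Let $\vartheta:=\eta^{1/4}+(N\eta)^{-1}$. A \emph{term} is a product $\vartheta^pX$, and its \emph{order} is $3p+3c(X)+e(X)$.

\begin{lemma}\label{triang}
$\D'X$ is a combination of terms with at least $c(X)$ wires. Each of them either has larger order than $X$, or has the same order, the same number of wires and more loops.
\end{lemma}

\begin{proof}
We use two conventions without further mention. Adjacent segments are multiplied by Lemma \ref{prod}, and a factor $H$ between them is first written as $E_0+(E_\eta-E_0)+(H-E_\eta)$. This keeps the segments of one-vertex loops short. A normalized trace that is left without vertices is a combination of products of scalar factors, the empty product included.

\emph{First derivatives.} By \eqref{dG},
\begin{align*}
\sqrt\eta\,\partial_\al S_r&=-\sum_{j=1}^rS_j\,(\eta^{-1/2}\hat V_\al)\,S_{r+1-j},\qquad\sqrt\eta\,\partial_\al E_\eta=\eta^{1/4}\av{\eta^{1/4}V_\al},\\
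\sqrt\eta\,\partial_\al(\eta^{-1/2}\hat A_i)&=\partial_\al A_i-\av{\partial_\al A_i}-\varrho^{-1}\tr\big(\hat A_i\,\partial_\al\Im G(\eta)\big).
\end{align*}
Here $\varrho\av B=(N\eta)^{-1}\Tr(S_1(\eta)BS_1(-\eta))$ is a loop whenever $B$ is a vertex, and the last trace is a combination of loops with two vertices. The first formula also gives the derivatives of $\psi_r$ and $\varrho^{-1}$. Small vertices stay small. So $\sqrt\eta\,\partial_\al$ produces diagrams with one free index $\al$, and no wire is lost. If $\al$ sits on a simple vertex, then that vertex either lies inside the differentiated segment or belongs to a newly created loop.

\emph{Summing two free indices.} If one of them sits on a small vertex, the sum over $\al\in\I$ is a new wire. If both sit on simple vertices, write
\[
\sum_\al\hat V_\al\otimes\hat V_\al=\sum_i\sigma_i\hat A_i\otimes\hat A_i-\sum_{j\in\J}\sigma_j(A_j-\av{A_j})\otimes(A_j-\av{A_j}).
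\]
The first sum is a new chord. In the second, expand the product and regard $\av{A_j}$ as a separate loop. If the two $A_j$ lie on different loops, then \eqref{merge} merges these loops and produces a factor $(N\eta)^{-2}$. If they lie on the same loop, we use \eqref{Phi0}. Its last term reverses a part of the loop and produces a factor $(N\eta)^{-1}$; for $\beta=1$ all our matrices are symmetric. Its first two terms \emph{split} the loop into two correctly normalized loops. Thus every outcome except a split adds at least $3$ to the order.

\emph{Two different factors.} By the Leibniz rule, $\D'X$ consists of terms in which $\D'$ acts on one factor, and terms in which $\sqrt\eta\,\partial_\al$ acts on each of two different factors. The factors are the segments, the vertices, the scalar factors and $\varrho^{-1}$. In terms of the second kind at most two scalar factors are lost, so the order increases unless there is a split. A split requires that two different segments of one loop were differentiated. In that case no scalar factor is lost, and both new loops contain a vertex. It remains to show that $\D'$ acting on one factor always increases the order.

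\emph{The center.} Let $\Xi(B):=\sum\hat V_\al B\hat V_\al-2k\tr B+\frac1{2k}\tr(HB)H$. This is the sum over two free indices with the split removed, so it contributes at least $3$ to the order. Let $z=E_\eta+\text{const}$ be non-real, $G=(H-z)^{-1}$ and $m=\tr G$. From $\Delta H=-H$ and $\tr HG=1+zm$ we get
\begin{equation}\label{logdet}
\Delta\tr\log(H-z)=-P(z,m)-\tr G\,\Xi(G)-m\,\Delta E_\eta .
\end{equation}
Take $z=E_\eta+i\eta$. By \eqref{center}, $\Im\tr\log(H-z)$ does not depend on $g$. This and the derivative of \eqref{center} in $\eta$ give
\begin{equation}\label{dE}
\varrho\,\Delta E_\eta=-\Im\big[P(z,m)+\tr G\,\Xi(G)\big],\qquad\varrho\,\partial_\eta E_\eta=-\Re\psi_1(\eta).
\end{equation}
By \eqref{KM}, $P(z,m)$ is a polynomial in scalar factors without constant term. So $\D E_\eta$ is a combination of terms of positive order. The further factor $\eta$ in $\D'$ settles the case of $E_\eta-E_0$.

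\emph{Segments.} For $z=E_\eta+iy$ and $\pm y>0$, the same computation gives
\begin{gather*}
\D G=G\,\Xi(G)\,G+\mathsf a\,G+\mathsf b\,G^2,\\
\mathsf a=\frac12-\frac{1+zm}{2k},\qquad\mathsf b=\omega(z)m+\frac12\Big(1-\frac1k\Big)z\mp i\kappa+\D E_\eta .
\end{gather*}
Differentiating $r-1$ times in $y$ gives $\D'S_r$. The part with $\Xi$ has order at least $3$, and it either contains a new chord or consists of products of segments. The part with $\mathsf a$ is made of matrices $\eta S_j=\sqrt\eta\cdot\sqrt\eta S_j$, with combinations of diagrams as coefficients. The part with $\mathsf b$ is made of the matrices
\[
(y^j\partial_y^j\mathsf b)\,\frac\eta{|y|}S_{r+1-j},\qquad0\le j\le r-1 .
\]
By \eqref{KM} and the smoothness of $m_\rho$ up to the bulk, $y^j\partial_y^j\mathsf b$ is a combination of terms of positive order plus a deterministic $O(|y|)$. The deterministic part again gives $\eta S_{r+1-j}$. So all terms of $\D'S_r$ have positive order, and those that add no vertex to the loop are short. The same follows for short segments.

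\emph{The remaining factors.} Up to a deterministic $O(\eta)$, $\D'\psi_r$ is $\eta^{-1}\tr\D'S_r$. Its terms have order at least $3$, except those that come from the positive order part of $\mathsf b$. These are multiplied by $|y|^{-1}\tr S_j=(\eta/|y|)\psi_j+O(\eta)$ with $j\ge2$, so they have order at least $2$. Hence the order increases. For $\varrho^{-1}$ use $\D\varrho^{-1}=-\varrho^{-2}\D\varrho+\varrho^{-3}\sum(\partial_\al\varrho)^2$. A small vertex gains a factor $\eta$. For a simple vertex, applying $\D$ to $\tr(\hat A_i\Im G(\eta))=0$ gives
\[
\D\hat A_i=\tfrac12\big(\Delta A_i-\av{\Delta A_i}\big)-\varrho^{-1}\tr\big(\hat A_i\,\D\Im G(\eta)\big)-\varrho^{-1}\sum_\al\tr\big(\partial_\al\hat A_i\,\partial_\al\Im G(\eta)\big).
\]
After multiplication by $\sqrt\eta$, the first part has a small vertex and a factor $\eta^{1/4}$. The second part is covered by the case of segments. In the third part no split occurs, since the two free indices either involve a small vertex or lie on different loops.
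\end{proof}

\subsection{Completing the proof of Proposition \ref{restore}}
Iterate \eqref{flow}, using Lemma \ref{triang} and bounding each factor $\vartheta$ by $\eta_0^{1/4}+N^{-\delta}$. Each step costs a factor $C\log N$. A diagram has at most $2c$ loops, so after a bounded number of steps all terms that remain under an integral have order as large as we wish. By Lemma \ref{network} and the hypothesis, their contribution is smaller than any prescribed power of $N$. This is the only place where the size of $\gamma'$ matters.

The other terms are evaluated at $\eta_0$. They have at least $c(X)$ wires and at least the order of $X$. Proposition \ref{init} and Lemma \ref{network} therefore give, uniformly on $[\eta_*,\eta_0]$,
\begin{equation}\label{EX}
|\E X|\le N^{o(1)}\min\big(N^{-\gamma_1c(X)},N^{-\gamma_2e(X)}\big),\qquad\gamma_2:=\tfrac13\min(\gamma_1,c_0/4,\delta).
\end{equation}

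For (R1), apply this to $|\psi_1(y)|^{2p}$. For (R2), take the $2p$-th power. For the operators $T$ in (R3) and (R5), take $\Tr(T^*T)^p$. As $D^2$ is $\log N$ times a combination of segments, these are combinations of diagrams with $2p$ chords, up to a factor $N^{2+o(1)}$. There is one loop for (R3), there are two loops for the first two operators in (R5), and there are $2p$ loops for the third. Since $p$ is arbitrary, Markov's inequality bounds (R1) by $N^{-\gamma_2}+N^{-\gamma_0}$, and (R2), (R3), (R5) by $N^{-\gamma_1}$, in the sense of $\prec$.

For (R4), write $R=R(U(y))=R'+R''$, where $R'$ is the $\I\times\I$ block. Lemma \ref{basic} (4) now gives $\|R''\|\prec N^{-\gamma_1/2}+N^{-\delta}$. Let $\sigma$ be the diagonal matrix of signs. Then $\Tr(\sigma R\sigma R^*)^p$ is, up to a factor $N^{1+o(1)}$, a combination of diagrams with $2p$ chords. Since $\sigma R'\sigma=R'$, the inequalities of H\"older and Young give
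\[
\E\Tr|R'|^{2p}\le2\big|\E\Tr(\sigma R\sigma R^*)^p\big|+C_p\E\Tr|R''|^{2p}.
\]
With \eqref{EX} we obtain $\|R\|\prec N^{-\gamma_1/2}+N^{-\delta}$.

These bounds hold at the center $E_\eta$, simultaneously for all $E_0$ in a compact interval. The map $E_0\mapsto E_\eta$ is continuous and w.h.p.\ within $o(1)$ of the identity. So they hold at all centers in a slightly smaller interval. \qed

\section{Proofs of Remaining Statements}\label{sec_rest}

We use the following special case of \cite[Theorem 1.9]{BH}. Let $\beta\in\{1,2\}$ and $s(\zeta)=b_N+\sum_{j\le N}(y_j-\zeta)^{-1}$, with a real constant $b_N$ and random real points $y_j$. Suppose that for every $p\ge1$, locally uniformly in $\zeta_1,\dots,\zeta_p\in\C\setminus\R$,
\begin{multline}\label{loop}
\E\Big[\Big(\frac{2-\beta}\beta s'(\zeta_1)+s(\zeta_1)^2+1\Big)\prod_{j=2}^ps(\zeta_j)\Big]\\
+\frac2\beta\sum_{j=2}^p\E\Big[\partial_{\zeta_j}\frac{s(\zeta_1)-s(\zeta_j)}{\zeta_1-\zeta_j}\prod_{l\ne1,j}s(\zeta_l)\Big]=o(1)\,\E M^{p+1},
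\end{multline}
where $M:=1+\max_j|s(\zeta_j)|$. Then $\sum\delta_{y_j}$ converges in law, for the vague topology, to $\mathrm{Sine}_\beta$ with intensity $1/\pi$.

\begin{proof}[Proof of Theorem \ref{univ} (2)]
Fix a small $\delta<\gamma_1/10$, the scale $\eta=N^{-1+\delta}$ and a point $E_0$ in the bulk. Put $\rho_0:=\pi\rho(E_0)$, $\omega_0:=\omega(E_0)$ and
\[
z_\zeta:=E_\eta+\frac\zeta{N\rho_0},\qquad G_\zeta:=(H-z_\zeta)^{-1},\qquad s(\zeta):=\frac{\tr G_\zeta-\Re m_\rho(E_0+i0)}{\rho_0}.
\]
The corresponding points are $y_j=N\rho_0(x_j-E_\eta)$. Let
\[
\Lambda:=\tr\log(H-z_{\zeta_1})-\tr\log(H-E_\eta-i\eta),\qquad\Theta:=\prod_{j=2}^ps(\zeta_j).
\]
We will show that \eqref{loop} is the identity $\E[\Theta\,\Delta\Lambda+\sum_\al\partial_\al\Theta\,\partial_\al\Lambda]=0$. All terms are polynomially bounded, so it suffices to estimate them w.h.p. For $\zeta\in\{\zeta_1,\dots,\zeta_p\}$ we have $\tr|G_\zeta|^2\le CNM$ and $\|G_\zeta\|\le CN$. The matrices $T_\zeta:=\eta D^{-2}(G_\zeta-G(\eta))$ and $T'_\zeta:=\eta^2D^{-2}G_\zeta^2$ satisfy
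\begin{equation}\label{T}
\|T_\zeta\|_2\prec N^\delta\sqrt{N\eta},\qquad\|T'_\zeta\|_2\prec N^{2\delta}\sqrt{N\eta}.
\end{equation}

We compute $\Delta\Lambda$ from \eqref{logdet}. By \eqref{dE} and Lemma \ref{network}, both $\Delta E_\eta$ and the contribution of the point $E_\eta+i\eta$ are $o(1)$. At $z_\zeta$ we have $P(z_\zeta,\tr G_\zeta)=\omega_0\rho_0^2(s(\zeta)^2+1)+o(M^2)$. The chord in $\tr G_\zeta\Xi(G_\zeta)$ equals
\[
(N\eta)^{-1}\Tr\Sigma\big(U(\eta)+T_\zeta\big)\big(U(\eta)+T_\zeta\big)\prec N^{2\delta-\gamma_1/2}.
\]
Here we used \eqref{T}, Lemma \ref{basic} (5) and the bound $N^{-\gamma_1}$ for (R2), (R3), (R5). In the sum over $\J$, omitting the hats costs $O(M(N\eta)^{-1/2})$, by \eqref{bessel} and Lemma \ref{basic} (1). What remains of $\tr G_\zeta\Xi(G_\zeta)$ is
\[
\frac{2-\beta}N\tr\omega(H)G_\zeta^2=(2-\beta)\omega_0\rho_0^2s'(\zeta)+o(M).
\]
Since $2-\beta=(2-\beta)/\beta$, we conclude that
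\[
\Delta\Lambda=-\omega_0\rho_0^2\Big(\frac{2-\beta}\beta s'(\zeta_1)+s(\zeta_1)^2+1\Big)+o(M^2).
\]

Next, $\partial_\al\Lambda=\tr\hat V_\al(G_{\zeta_1}-G(\eta))$ and $\partial_\al s(\zeta_j)=-\rho_0^{-1}\tr\hat V_\al G_{\zeta_j}^2$. Decompose the sum of their products into a chord and a sum over $\J$. By the third bound in (R5) and \eqref{T}, the chord is $\prec N^{3\delta-\gamma_1}$. In the sum over $\J$, omitting the hats and $G(\eta)$ costs $O(M^2(N\eta)^{-1/2})$, again by \eqref{bessel}. As $1+(2-\beta)=2/\beta$, \eqref{merge} gives
\begin{align*}
\sum_\al\partial_\al\Lambda\,\partial_\al s(\zeta_j)&=-\frac2{\beta\rho_0N^2}\tr\omega(H)G_{\zeta_1}G_{\zeta_j}^2+o(M^2)\\
&=-\frac2\beta\,\omega_0\rho_0^2\,\partial_{\zeta_j}\frac{s(\zeta_1)-s(\zeta_j)}{\zeta_1-\zeta_j}+o(M^2).
\end{align*}
This proves \eqref{loop}. Hence, for each $E_0$, the points $N\rho(E_\eta)(x_j-E_\eta)$ converge to $\mathrm{Sine}_\beta$ with intensity one.

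Finally, by \eqref{center} and (R1), we have w.h.p.\ $\partial E_\eta/\partial E_0=\Im m_\rho(E_0+i\eta)/\varrho=1+o(1)$ and $E_\eta-E_0=o(1)$, uniformly on $J$. So if $E_0$ is uniform on $J$, the conditional law of $E_\eta$ given $g$ is within $o(1)$ of the uniform law in total variation. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a compact interval $J$ in the bulk and $s>0$. Let $M^\le$ and $M^>$ be the numbers of $j$ with $x_j\in J$ for which $\tilde x_{j+1}-\tilde x_j\le s$ and $\tilde x_{j+1}-\tilde x_j>s$, respectively.

Let $s'<s$. For a point configuration $\mathcal X$, let $n_L(\mathcal X)$ be the number of its points in $[0,L]$ that are followed by a gap of length at most $s'$. Let $\mathcal X_E$ be the configuration in Theorem \ref{univ} (2), and let $J'$ be a compact interval in the interior of $J$. Each eigenvalue is counted in $n_L(\mathcal X_E)$ for a set of energies $E$ of $\rho$-measure at most $(1+o(1))L/N$. Therefore
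\[
\int_{J'}\frac{n_L(\mathcal X_E)}L\,\rho(E)\,dE\le(1+o(1))\frac{M^\le}N .
\]
The function $n_L$ is almost surely continuous at $\mathrm{Sine}_\beta$. By Theorem \ref{univ} (2),
\[
\limsup_{n\to\infty}\E\int_{J'}\Big(\mathcal G_\beta(s')-\frac{n_L(\mathcal X_E)}L\Big)_+\rho(E)\,dE\le C\,\E\Big(\mathcal G_\beta(s')-\frac{n_L(\mathrm{Sine}_\beta)}L\Big)_+ .
\]
The processes $\mathrm{Sine}_1$ and $\mathrm{Sine}_2$ are mixing, since their correlation functions are Pfaffians or determinants of kernels that vanish at infinity \cite{Mehta}. By the ergodic theorem, the right-hand side tends to zero as $L\to\infty$. Let $s'\uparrow s$ and $J'\uparrow J$. As $\mathcal G_\beta$ is continuous, we obtain $M^\le/N\ge\mathcal G_\beta(s)\int_J\rho-o(1)$ in probability. In the same way, $M^>/N\ge(1-\mathcal G_\beta(s))\int_J\rho-o(1)$.

By \eqref{kolm}, $(M^\le+M^>)/N\to\int_J\rho$, so both bounds are asymptotic equalities. Now pass to a subsequence along which the endpoints of $I_N/N$ converge, and approximate the corresponding energy interval from inside by intervals $J$. By \eqref{kolm}, the omitted eigenvalues form an arbitrarily small fraction. Hence $\widehat{\mathcal G}(I_N,s)\to\mathcal G_\beta(s)$ in probability for every $s>0$. Both functions are monotone with values in $[0,1]$, and $\mathcal G_\beta$ is a continuous distribution function. So the convergence is uniform in $s$ and holds in mean.
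\end{proof}

\end{document}
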